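\documentclass[12 pt]{article}
\usepackage{amsmath}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{A note on comparison for free minimal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
	A minimal action of a countable group on Cantor space has \emph{comparison} if one clopen set can be cut up and translated into another whenever it is smaller for every invariant measure. Boldrini and Prasad \cite{BP} recently gave topologically free counterexamples for the free group of infinite rank. We show that comparison can fail for free actions and for finitely generated groups: every free product of two infinite countable groups, and in particular $F_2$, has a free minimal subshift without comparison. By contrast, all free minimal Cantor actions of $F_2\times F_2$ have comparison.
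	\let\thefootnote\relax\footnote{2020 Mathematics Subject Classification. Primary: 37B05; Secondary: 37B10, 20E06.}
\end{abstract}

Throughout, $G$ is a countably infinite group, and a \emph{Cantor $G$-flow} is an action of $G$ by homeomorphisms on a Cantor space $X$. The flow is \emph{minimal} if all orbits are dense. It is \emph{free} if each $g\neq 1_G$ has no fixed points, and \emph{topologically free} if the fixed points of each $g\neq 1_G$ form a nowhere dense set. A \emph{subshift} is a closed invariant subset of $\Lambda^G$ for a finite set $\Lambda$, where $(g\cdot x)(h) = x(hg)$. Given a subgroup $H\leq G$, we write $M_H(X)$ for the set of $H$-invariant Borel probability measures on $X$. We write $\mu(f)$ for $\int f\, d\mu$, and $G$ acts on functions by $(gf)(x) = f(g^{-1}x)$.

Given $u, w\in C(X,\N)$, we write $u\preceq w$ if there are $u_0,\dots,u_{n-1}\in C(X,\N)$ and $g_0,\dots,g_{n-1}\in G$ with
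$$u = \sum_{j<n} u_j\qquad\text{and}\qquad \sum_{j<n} g_ju_j\leq w.$$
This relation is transitive and compatible with sums. For clopen sets $A$ and $B$, the relation $1_A\preceq 1_B$ says that $A$ has a finite clopen partition whose pieces can be translated to disjoint subsets of $B$. A minimal Cantor flow has \emph{comparison} if $1_A\preceq 1_B$ whenever $A$ and $B\neq\emptyset$ are clopen and $\mu(A) < \mu(B)$ for all $\mu\in M_G(X)$. If the same hypothesis always yields $1_A\preceq k1_B$, we say that the flow has \emph{$k$-fold comparison}. This follows from $(k-1)$-comparison in the sense of Kerr \cite{K}.

Glasner and Weiss \cite{GW} proved comparison for $G = \Z$, and through the work of Kerr \cite{K} the property has become a basic tool in the classification of crossed products. It holds for groups of subexponential growth \cite{DZ} and for free actions of elementary amenable groups \cite{KN}; see \cite{GL} for recent work on general amenable groups. It also holds for amenable actions of non-abelian free groups \cite{GGKN}. In the other direction, Ara and Exel \cite{AE} found related failures of Tarski's alternative for non-minimal actions. Boldrini and Prasad \cite{BP}, working with refinement monoids, recently constructed topologically free minimal flows of $F_\infty$ without comparison. To our knowledge, it has remained open whether comparison can fail for a free minimal flow, and whether it can fail for a minimal flow of a finitely generated group. We answer both questions at once.
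\vspace{2 mm}

\begin{theorem}
	\label{IntroThm:Subshift}
	Suppose some finite index subgroup of $G$ is a free product of two infinite groups. Then there is a free minimal subshift over $G$ which admits invariant measures and does not have $k$-fold comparison for any $k\geq 1$.
\end{theorem}
\vspace{2 mm}

The hypothesis holds for all non-amenable virtually free groups, such as $F_2$ and $\mathrm{SL}_2(\Z)$, and for all non-trivial free products other than $\Z/2*\Z/2$. By Stallings' theorem, it also holds for all finitely generated, virtually torsion-free groups with infinitely many ends.

The examples can be placed over any free minimal flow with an invariant measure. A factor map $\pi\colon X\to Y$ is \emph{almost 1-1} if $\pi^{-1}(\{\pi(x)\}) = \{x\}$ for comeagerly many $x\in X$.
\vspace{2 mm}

\begin{theorem}
	\label{IntroThm:Extension}
	Let $G = G_1*G_2$ with $G_1$ and $G_2$ infinite, and let $Y$ be a free minimal Cantor $G$-flow with an invariant measure. Then there is a minimal subflow $X\subseteq Y\times 2^G$ which does not have $k$-fold comparison for any $k\geq 1$. The projection $X\to Y$ is almost 1-1 and has a $G$-equivariant Borel section.
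\end{theorem}
\vspace{2 mm}

Zucker \cite{Z}, building on work of Weiss \cite{W} and Elek \cite{E}, constructs free minimal Cantor flows which model every free probability measure-preserving action of $G$. Taking $Y$ to be one of these and using the section, we see that a single free minimal flow without comparison models all such actions.

We build $X$ by adapting the main idea of \cite{Z}. Minimality is forced by planting patterns along syndetic sets whose densities have a small sum, so that most coordinates are never touched. Earlier forms of this device appear in \cite{Wi} and \cite{FW}. In \cite{Z}, the untouched coordinates store a measure-preserving action. We instead hand them to the two players of a game. The game, and the method of combining strategies along a coset, are adapted from Marks \cite{M}; finite versions of his games are used in \cite{BCG}.

Non-amenability alone is not responsible for these examples, as our last result shows.
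\vspace{2 mm}

\begin{theorem}
	\label{IntroThm:Direct}
	Let $G = G_1\times G_2$, where each factor contains an element of infinite order. Then every free minimal Cantor $G$-flow has comparison.
\end{theorem}
\vspace{2 mm}

Here the action need not be amenable, and it may or may not have invariant measures. The proof rounds real-valued functions along the orbits of amenable subgroups, in the spirit of Naryshkin \cite{N}.

\section{Spaced sets and tilings}
\label{Sec:Tilings}

We start with two standard facts about a free Cantor $G$-flow $X$. Let $Q\subseteq G$ be finite and symmetric with $1_G\in Q$. We call $V\subseteq X$ \emph{$Q$-spaced} if the sets $gV$ for $g\in Q$ are pairwise disjoint. In this case, each set of the form $Qx$ contains at most one point of $V$.
\vspace{2 mm}

\begin{lemma}
	\label{Lem:Spaced}
	Every clopen $D\subseteq X$ contains a $Q$-spaced clopen set $V$ with $D\subseteq Q^2V$.
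\end{lemma}

\begin{proof}
	Using freeness and compactness, partition $D$ into $Q$-spaced clopen sets $D_0,\dots,D_{n-1}$. Recursively set $V_j = D_j\setminus \bigcup_{i<j}Q^2V_i$, and take $V = \bigcup_{j<n} V_j$.
\end{proof}
\vspace{2 mm}

Let $H\leq G$. An \emph{$H$-tiling} of $X$ consists of clopen sets $V_0,\dots,V_{n-1}$ and finite \emph{shapes} $S_0,\dots,S_{n-1}\subseteq H$, each containing $1_G$, so that the sets $gV_j$ for $j<n$ and $g\in S_j$ partition $X$. The \emph{tiles} are the sets $S_jx$ with $x\in V_j$, and the \emph{base} is $V = \bigcup_j V_j$. Given $f\in C(X,\R)$, define $\Sigma f\in C(X,\R)$ by letting $\Sigma f(x)$ be the sum of $f$ over the tile containing $x$ when $x\in V$, and $0$ otherwise. Then
\begin{equation}
	\label{Eq:Tiles}
	\mu(\Sigma f) = \mu(f)\quad\text{for every }\mu\in M_H(X).
\end{equation}

\begin{lemma}
	\label{Lem:Tiling}
	If $H$ is infinite and $N\geq 1$, there is an $H$-tiling all of whose tiles have at least $N$ points. Its base $V$ satisfies $0<\mu(V)\leq 1/N$ for every $\mu\in M_H(X)$.
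\end{lemma}

\begin{proof}
	Choose $Q\subseteq H$ as above with $|Q|\geq N$, and apply Lemma~\ref{Lem:Spaced} with $D = X$ to obtain $V$. Enumerate $Q^2$ with the members of $Q$ listed first. Attach each $x\in X$ to the point $g^{-1}x$, where $g$ is the first member of $Q^2$ with $x\in gV$. For $v\in V$, the set of $g\in Q^2$ for which $gv$ is attached to $v$ contains $Q$ and is a locally constant function of $v$. Partitioning $V$ according to this set gives the tiling. The bounds on $\mu(V)$ follow from \eqref{Eq:Tiles} with $f = 1$.
\end{proof}
\vspace{2 mm}

\section{A minimal flow with many free coordinates}
\label{Sec:Minimal}

Fix a free minimal Cantor $G$-flow $Y$ and a measure $\nu\in M_G(Y)$. Since the orbits are infinite, $\nu$ has no atoms. Given disjoint open sets $Z_0, Z_1\subseteq Y$ and a point $y\in Y$, set $I(y) = \{i\}$ if $y\in Z_i$, and set $I(y) = \{0,1\}$ if $y\notin Z_0\cup Z_1$. We define
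$$X(Z_0, Z_1) = \{(y,x)\in Y\times 2^G: x(g)\in I(gy)\text{ for every }g\in G\}.$$
This set is closed and invariant for the diagonal action. Its fiber over $y$ is the full product $\prod_{g\in G} I(gy)$. Setting $x_y(g) = \min I(gy)$, the map $y\mapsto (y, x_y)$ is a $G$-equivariant Borel section of the projection to $Y$. In particular, $X(Z_0,Z_1)$ has an invariant measure.
\vspace{2 mm}

\begin{prop}
	\label{Prop:Minimal}
	There are disjoint open sets $Z_0, Z_1\subseteq Y$ with $\nu(Z_0\cup Z_1)\leq 1/2$ so that $X(Z_0,Z_1)$ is a free minimal Cantor flow and an almost 1-1 extension of $Y$.
\end{prop}

\begin{proof}
	Let $(O_n, F_n, p_n)_{n\geq 0}$ list all triples in which $O_n\subseteq Y$ is clopen, $F_n\subseteq G$ is finite and contains $1_G$, and $p_n\in 2^{F_n}$. The sets $U_n = \{(y,x): y\in O_n,\ x|_{F_n} = p_n\}$ form a basis for $Y\times 2^G$. We build disjoint clopen sets $Z_0^n$ and $Z_1^n$, increasing with $n$ and starting from $Z_0^0 = Z_1^0 = \emptyset$. Write $X^n = X(Z_0^n, Z_1^n)$.

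	If $U_n\cap X^n = \emptyset$, we make no change at stage $n$. Otherwise fix $(y,x)\in U_n\cap X^n$, and choose a clopen set $W_n$ with $y\in W_n\subseteq O_n$ which is small enough that the following hold.
	\begin{itemize}
		\item
		The sets $gW_n$ for $g\in F_n$ are pairwise disjoint.
		\item
		Each of these sets is contained in $Z_0^n$, contained in $Z_1^n$, or disjoint from both.
		\item
		$|F_n|\cdot\nu(W_n)\leq 2^{-n-2}$.
	\end{itemize}
	For $i<2$, set $Z_i^{n+1} = Z_i^n\cup\bigcup\{gW_n: g\in F_n,\ p_n(g) = i\}$. If $g\in F_n$ and $gW_n\subseteq Z_i^n$, then $gy\in Z_i^n$, and so $p_n(g) = x(g) = i$. Hence $Z_0^{n+1}$ and $Z_1^{n+1}$ are disjoint. By construction, every point of $X^{n+1}$ lying over $W_n$ belongs to $U_n$.

	Let $Z_i = \bigcup_n Z_i^n$, let $Z = Z_0\cup Z_1$, and let $X = X(Z_0,Z_1) = \bigcap_n X^n$. Then $\nu(Z)\leq 1/2$. Suppose $U_n$ meets $X$. Then it meets $X^n$, so $W_n$ was defined. As $Y$ is minimal, every orbit in $X$ has a point lying over $W_n$, and this point is in $U_n$. So $X$ is minimal. It is free because $Y$ is free, and being infinite and minimal, it has no isolated points.

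	Finally, every non-empty clopen $O\subseteq Y$ equals $O_n$ for some $n$ with $U_n\cap X\neq\emptyset$, and then $W_n\subseteq O\cap Z$. So $Z$ is dense, and some $y\in Y$ satisfies $Gy\subseteq Z$. Thus $\{(y,x)\in X: Gy\subseteq Z\}$ is a non-empty invariant $G_\delta$ set, which is comeager by minimality. Each of its points is alone in its fiber.
\end{proof}
\vspace{2 mm}

\section{The game}
\label{Sec:Game}

In this section and the next, $G = G_1*G_2$ with both factors infinite. We keep $Y$ and $\nu$ as above, and we let $X = X(Z_0,Z_1)$ be the flow from Proposition~\ref{Prop:Minimal}.

Each $g\neq 1_G$ is uniquely a product of \emph{syllables}, which are non-identity elements taken alternately from the two factors. For $j\in\{1,2\}$ and $n\geq 1$, let $L_j^n$ be the set of elements with $n$ syllables whose rightmost syllable is in $G_j$. Also set $L_j^0 = \{1_G\}$. We will use the following two facts, along with their counterparts with the indices exchanged.
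\begin{enumerate}
	\item
	\label{Enum:Unique}
	Every element of $G$ can be written uniquely as $hg$ with $h\in\bigcup_{n\geq 0} L_2^n$ and $g\in G_1$.
	\item
	\label{Enum:Lag}
	For $n\geq 1$, we have $L_1^nG_1\subseteq L_2^{n-1}G_1$.
\end{enumerate}

The next proposition replaces a continuous function on $X$ by a function which sees only $y$ and the single bit $x(1_G)$. The point is that the new function is still integer-valued.
\vspace{2 mm}

\begin{prop}
	\label{Prop:Game}
	For every $u\in C(X,\Z)$, there is a bounded Borel function $v(y,i)\in\Z$, defined for $y\in Y$ and $i\in I(y)$, with the following property. Whenever $\ell\colon Y\to 2$ is Borel and $\ell(y)\in I(y)$ for all $y$, there are Borel maps $\sigma_1,\sigma_2\colon Y\to X$ so that
	\begin{itemize}
		\item
		$\sigma_j$ is $G_j$-equivariant,
		\item
		$\sigma_j(y)$ has the form $(y,x)$ with $x(1_G) = \ell(y)$,
		\item
		$u(\sigma_1(y))\leq v(y,\ell(y))\leq u(\sigma_2(y))$ for every $y\in Y$.
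	\end{itemize}
\end{prop}

\begin{proof}
	By compactness, there are a finite clopen partition $\mathcal{P}$ of $Y$ and a finite set $K\subseteq G$ containing $1_G$ so that $u(y,x)$ depends only on $x|_K$ and on the piece of $\mathcal{P}$ containing $y$. Let $r$ bound the number of syllables of the members of $K$.

	Given $y\in Y$ and $i\in I(y)$, the game $\Gamma(y,i)$ starts by setting $x(1_G) = i$ and lasts for $r$ rounds. In round $n$, Player 1 chooses the values of $x$ on $K\cap L_1^n$, and then Player 2 chooses the values of $x$ on $K\cap L_2^n$. All choices must satisfy $x(g)\in I(gy)$. The fiber over $y$ is a full product, so the resulting pattern on $K$ extends to a point $(y,x)\in X$. The payoff is $u(y,x)$, which Player 1 tries to maximize and Player 2 tries to minimize.

	This is a finite game of perfect information, so it has a value $v(y,i)\in\Z$. Player 1 has a strategy ensuring a payoff of at least $v(y,i)$, and Player 2 has a strategy ensuring a payoff of at most $v(y,i)$. The game depends only on $i$, the piece of $\mathcal{P}$ containing $y$, and the sets $I(gy)$ for $g\in K$. So only finitely many games occur, each on a Borel set of parameters, and $v$ is bounded and Borel. Fix optimal strategies for both players in each of these games.

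	We define $\sigma_1(y) = (y,x_y)$ by specifying $x_y$ on $L_2^nG_1$, by induction on $n$ and for all $y$ at once. We will always have $x_y(g)\in I(gy)$. For $g\in G_1$, set $x_y(g) = \ell(gy)$. Now let $n\geq 1$ and $g\in G_1$. For $h\in L_2^n\setminus K$, set $x_y(hg) = \min I(hgy)$. If $n\leq r$, consider the values $x_y(hg)$ for
	$$h\in K\cap\Big(\bigcup_{m\leq n}L_1^m\cup\bigcup_{m<n}L_2^m\Big).$$
	By fact~\ref{Enum:Lag}, all of them have already been defined. Viewed as a function of $h$, they form a legal position of $\Gamma(gy,\ell(gy))$ in which Player 2 is to move in round $n$. We use the move prescribed by Player 2's strategy to define $x_y(hg)$ for $h\in K\cap L_2^n$.

	By fact~\ref{Enum:Unique}, each coordinate of $x_y$ is defined exactly once. So $\sigma_1$ is a Borel map into $X$. The rule defining $x_y(hg)$ refers only to $h$, the point $gy$, and earlier values of the form $x_y(h'g)$. It follows by induction on $n$ that $x_y(h'g) = x_{gy}(h')$ for all $h'\in L_2^nG_1$ and $g\in G_1$. Hence $\sigma_1$ is $G_1$-equivariant. Lastly, $x_y|_K$ is a play of $\Gamma(y,\ell(y))$ in which Player 2 follows the optimal strategy, so $u(\sigma_1(y))\leq v(y,\ell(y))$.

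	To define $\sigma_2$, exchange the indices and use the strategies of Player 1. The move of Player 1 in round $n$ depends only on rounds $m<n$, so once again all of the required values are available.
\end{proof}
\vspace{2 mm}

\section{Two clopen sets}
\label{Sec:Sets}

We now exhibit the failure of comparison. Think of the $1$'s in a configuration as tokens. The set $A$ will contain one point for every $q$ tokens, counted along $G_1$-orbits, and $B$ will contain slightly more than one point for every $q$ tokens, counted along $G_2$-orbits. To move $A$ into $B$, each token would have to carry a fraction of a point from one family of orbits to the other. Proposition~\ref{Prop:Game} shows that it can only carry a whole number of points.
\vspace{2 mm}

\begin{proof}[Proof of Theorem~\ref{IntroThm:Extension}]
	It only remains to show that $X$ fails $k$-fold comparison for a given $k\geq 1$. Set $q = k+1$, and fix an integer $N>4q^2$. Write $Z = Z_0\cup Z_1$, and choose a clopen set $C\subseteq Z$ with $\nu(Z\setminus C)\leq 1/(4k)$. Let $\chi$ be the indicator function of $Y\setminus C$, and define $t\in C(X,\{0,1\})$ by
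	$$t(y,x) = \chi(y)\,x(1_G).$$

	For $j\in\{1,2\}$, use Lemma~\ref{Lem:Tiling} to find a $G_j$-tiling of $X$ whose tiles have at least $N$ points, and write $\Sigma_j$ for its summation operator. Choose clopen sets $A,B\subseteq X$ so that
	\begin{align*}
		\Sigma_1 1_A &= \lfloor \Sigma_1t/q\rfloor &&\text{on the base of the first tiling,}\\
		\Sigma_2 1_B &= \lfloor \Sigma_2t/q\rfloor+1 &&\text{on the base of the second tiling.}
	\end{align*}
	To do this, order each shape and take the required number of initial points from each tile. There is room because $q\geq 2$ and $N\geq 2$. By \eqref{Eq:Tiles} and Lemma~\ref{Lem:Tiling}, we have
	\begin{align}
		\mu(t)/q - 1/N&\leq \mu(A)\leq \mu(t)/q &&\text{for }\mu\in M_{G_1}(X),\label{Eq:A}\\
		\mu(t)/q&<\mu(B)\leq \mu(t)/q+1/N &&\text{for }\mu\in M_{G_2}(X).\label{Eq:B}
	\end{align}
	In particular, $B\neq\emptyset$ and $\mu(A)<\mu(B)$ for every $\mu\in M_G(X)$.

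	Towards a contradiction, suppose that $1_A\preceq k1_B$. Given $H\leq G$, let $\partial_H$ be the subgroup of $C(X,\Z)$ generated by the functions $gf-f$ with $g\in H$ and $f\in C(X,\Z)$. Our assumption yields $d\in\partial_G$ with $1_A+d\leq k1_B$. The identity $ghf-f = (g(hf)-hf)+(hf-f)$ shows that $\partial_G = \partial_{G_1}+\partial_{G_2}$, so write $d = d_1+d_2$ with $d_j\in\partial_{G_j}$. Set $u = 1_A+d_1\in C(X,\Z)$, so that $u+d_2\leq k1_B$. Every $G_j$-invariant measure vanishes on $\partial_{G_j}$. So \eqref{Eq:A} and \eqref{Eq:B} give
	\begin{align}
		\mu(u-t/q)&\geq -1/N &&\text{for }\mu\in M_{G_1}(X),\label{Eq:U1}\\
		\mu(u-kt/q)&\leq k/N &&\text{for }\mu\in M_{G_2}(X).\label{Eq:U2}
	\end{align}

	Let $v$ be the function which Proposition~\ref{Prop:Game} associates to $u$, and define
	$$\alpha(y) = \min_{i\in I(y)}\Big(v(y,i)-\frac{\chi(y)\,i}{q}\Big),\qquad \beta(y) = \max_{i\in I(y)}\Big(v(y,i)-\frac{k\chi(y)\,i}{q}\Big).$$
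	First let $\ell(y)$ be the least $i$ attaining the minimum, and consider the resulting map $\sigma_1$. The pushforward of $\nu$ by $\sigma_1$ is $G_1$-invariant, and $(u-t/q)\circ\sigma_1\leq\alpha$. So \eqref{Eq:U1} gives $\nu(\alpha)\geq -1/N$. Next let $\ell(y)$ be the least $i$ attaining the maximum, and consider the resulting map $\sigma_2$. The pushforward of $\nu$ by $\sigma_2$ is $G_2$-invariant, and $(u-kt/q)\circ\sigma_2\geq\beta$. So \eqref{Eq:U2} gives $\nu(\beta)\leq k/N$. Together,
	\begin{equation}
		\label{Eq:Upper}
		\nu(\beta-\alpha)\leq \frac{q}{N}<\frac{1}{4q}.
	\end{equation}

	We now bound $\beta-\alpha$ from below.
	\begin{itemize}
		\item
		If $y\in C$, then $I(y)$ is a singleton and $\chi(y) = 0$, so $\beta(y)-\alpha(y) = 0$.
		\item
		If $y\in Z\setminus C$, then $I(y)$ is a singleton and $\beta(y)-\alpha(y)\geq -k/q$.
		\item
		If $y\notin Z$, then $I(y) = \{0,1\}$ and $\chi(y) = 1$. If $v(y,1)\leq v(y,0)$, then $\alpha(y)\leq v(y,0)-1/q$ and $\beta(y)\geq v(y,0)$. If not, then $v(y,1)\geq v(y,0)+1$ because $v$ is integer-valued. In this case $\beta(y)\geq v(y,0)+1-k/q = v(y,0)+1/q$ and $\alpha(y)\leq v(y,0)$. Either way, $\beta(y)-\alpha(y)\geq 1/q$.
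	\end{itemize}
	Since $\nu(Y\setminus Z)\geq 1/2$ and $\nu(Z\setminus C)\leq 1/(4k)$, we obtain
	$$\nu(\beta-\alpha)\geq\frac{1}{2q}-\frac{k}{q}\cdot\frac{1}{4k} = \frac{1}{4q}.$$
	This contradicts \eqref{Eq:Upper}.
\end{proof}

\begin{rem}
	The proof rules out every inequality $1_A+d\leq k1_B$ with $d\in\partial_G$. So the failure is already visible in the ordered group of coinvariants, and $1_A+w\not\preceq k1_B+w$ for every $w\in C(X,\N)$.
\end{rem}
\vspace{2 mm}

To obtain subshifts, we need two published results. Every countably infinite group has a free minimal Cantor flow with an invariant measure (\cite{E}, Theorem 1; see also \cite{Z}). Furthermore, by a theorem of Bernshteyn \cite{B}, every free Cantor flow of such a group admits a continuous equivariant map into a free subshift on two symbols.
\vspace{2 mm}

\begin{proof}[Proof of Theorem~\ref{IntroThm:Subshift}]
	Let $H\leq G$ be a finite index subgroup which is a free product of two infinite groups. Combining the two results above and passing to the image, we get a free minimal subshift $Y\subseteq 2^H$ with an invariant measure. The $H$-flow $X\subseteq Y\times 2^H$ from Theorem~\ref{IntroThm:Extension} is then a free minimal subshift with an invariant measure.

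	Let $\tilde{X} = G\times_H X$ be the induced $G$-flow. It is the disjoint union of $[G:H]$ clopen translates of $X$, and $gX\cap X = \emptyset$ for $g\notin H$. It is free and minimal. It is also isomorphic to a subshift, since a finite generating clopen partition of $X$, together with the set $\tilde{X}\setminus X$, generates $\tilde{X}$. Restricting to $X$ and normalizing gives a bijection from $M_G(\tilde{X})$ to $M_H(X)$. Finally, if $A,B\subseteq X$ and $1_A\preceq k1_B$ in $\tilde{X}$, then every non-empty piece of $A$ is moved by an element of $H$. So the sets witnessing the failure of $k$-fold comparison in $X$ also witness it in $\tilde{X}$.
\end{proof}
\vspace{2 mm}

\section{From free products to direct products}
\label{Sec:Direct}

For the rest of the paper, $X$ is an arbitrary free minimal Cantor $G$-flow. We prove Theorem~\ref{IntroThm:Direct} by rounding a real-valued solution of the comparison problem. The first lemma, a standard variant of Tarski's theorem, provides this solution.
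\vspace{2 mm}

\begin{lemma}
	\label{Lem:Fractional}
	Let $A$ and $B\neq\emptyset$ be clopen, with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. Then there are $n\geq 1$, non-negative $f_0,\dots,f_{n-1}\in C(X,\R)$, and $g_0,\dots,g_{n-1}\in G$ with $1_A\leq\sum_j f_j$ and $\sum_j g_jf_j\leq 1_B$.
\end{lemma}

\begin{proof}
	Let $\mathcal{K}$ be the set of $f\in C(X,\R)$ with $f\leq\sum_j f_j$ for some non-negative $f_j$ and some $g_j$ satisfying $\sum_j g_jf_j\leq 1_B$. This set is convex and contains every non-positive function. If $1_A\notin\mathcal{K}$, the Hahn--Banach theorem gives a non-zero bounded functional $\lambda$ with $\lambda(f)\leq\lambda(1_A)$ for all $f\in\mathcal{K}$, and $\lambda$ must be positive. For $f\geq 0$, set
	$$\bar\lambda(f) = \sup\Big\{\sum_j\lambda(f_j): f_j\geq 0,\ g_j\in G,\ \sum_j g_jf_j\leq f\Big\}.$$
	Then $\bar\lambda$ is $G$-invariant, monotone, and positively homogeneous, and it is additive by the Riesz decomposition property. We have $\bar\lambda\geq\lambda$ and $\bar\lambda(1_B)\leq\lambda(1_A)\leq\bar\lambda(1_A)$. Finitely many translates of $B$ cover $X$, so $0<\bar\lambda(1)<\infty$. Normalizing gives $\mu\in M_G(X)$ with $\mu(B)\leq\mu(A)$, a contradiction.
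\end{proof}
\vspace{2 mm}

The rounding takes place inside abelian subgroups. We use the fact that free actions of $\Z^d$ on Cantor space are almost finite (\cite{Mat}, Lemma 6.3). That is, such an action has a sequence of tilings so that any choice of one shape from each tiling is a F{\o}lner sequence.
\vspace{2 mm}

\begin{lemma}
	\label{Lem:Abelian}
	Let $H\leq G$ be isomorphic to $\Z$ or $\Z^2$.
	\begin{enumerate}
		\item
		If $f\in C(X,\R)$ is non-negative and $\eta>0$, there is $u\in C(X,\N)$ so that $\mu(f)<\mu(u)\leq\mu(f)+\eta$ for all $\mu\in M_H(X)$.
		\item
		If $u,w\in C(X,\N)$ and $\mu(u)<\mu(w)$ for all $\mu\in M_H(X)$, then $u\preceq w$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	For the first item, take an $H$-tiling whose tiles have at least $2/\eta$ points. Choose $u\in C(X,\N)$ which vanishes off the base and satisfies $\Sigma f<u\leq\Sigma f+2$ on the base. Now apply \eqref{Eq:Tiles} and Lemma~\ref{Lem:Tiling}.

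	For the second item, consider a sequence of $H$-tilings as above. If each had a tile on which the sum of $u$ exceeds the sum of $w$, then the uniform measures on these tiles would accumulate at some $\mu\in M_H(X)$ with $\mu(u)\geq\mu(w)$. So one of the tilings satisfies $\Sigma u\leq\Sigma w$, and then $u\preceq\Sigma u\leq\Sigma w\preceq w$.
\end{proof}
\vspace{2 mm}

Rounding creates errors which are sparse along the orbits of a subgroup. The last lemma will let us absorb them into any non-empty clopen set.
\vspace{2 mm}

\begin{lemma}
	\label{Lem:Share}
	Let $H\leq G$ be infinite, let $F$ be a finite subset of the centralizer of $H$, and let $D\subseteq X$ be clopen with $HFD = X$. Then there is a clopen set $D'$ with $1_{D'}\preceq 1_D$ and $HD' = X$.
\end{lemma}

\begin{proof}
	Write $F = \{g_0,\dots,g_{n-1}\}$. By compactness, there is a finite $K\subseteq H$ so that $Kx$ meets $FD$ for every $x\in X$. Let $Q\subseteq H$ be a finite symmetric set containing $1_G$ and $n^2$ pairwise disjoint right translates of $K$. Then each set $Qx$ contains at least $n^2$ points of $FD$. Using Lemma~\ref{Lem:Spaced}, recursively choose $Q$-spaced clopen sets $D_j$ for $j<n$ with
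	$$D_j\subseteq D\setminus\bigcup_{i<j}D_i\subseteq Q^2D_j.$$
	Set $D' = \bigcup_j g_jD_j$. The $D_j$ are disjoint subsets of $D$, so $1_{D'}\preceq 1_D$.

	Given $x\in X$, there is $j<n$ so that $Qx$ contains at least $n$ points of $g_jD$. As $g_j$ commutes with $H$, the set $Qg_j^{-1}x$ contains at least $n$ points of $D$. At most one of them lies in each $D_i$, so one of them lies in $D\setminus\bigcup_{i<j}D_i$. Hence $g_j^{-1}x\in HD_j$, and $x\in HD'$.
\end{proof}
\vspace{2 mm}

\begin{proof}[Proof of Theorem~\ref{IntroThm:Direct}]
	For $i\in\{1,2\}$, fix an infinite cyclic subgroup $H_i\leq G_i$, and write $M_i = M_{H_i}(X)$. Then $G_1$ preserves $M_2$, and $G_2$ preserves $M_1$. Also $H_1H_2\cong\Z^2$, and the measures invariant under this group are those in $M_1\cap M_2$.

	Let $A$ and $B\neq\emptyset$ be clopen, with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. By compactness, there is $\epsilon>0$ with $\mu(B)-\mu(A)\geq\epsilon$ for all such $\mu$. Choose a non-empty clopen set $B_0\subsetneq B$ with more than $1/\epsilon$ pairwise disjoint translates, and set $B_1 = B\setminus B_0$. Then $B_1\neq\emptyset$ and $\mu(A)<\mu(B_1)$ for all $\mu\in M_G(X)$.

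	By minimality, there is a finite $F\subseteq G_1$ with $G_2FB_0 = X$. Lemma~\ref{Lem:Share} gives a clopen set $D'$ with $1_{D'}\preceq 1_{B_0}$ and $G_2D' = X$. So $F'D' = X$ for some finite $F'\subseteq G_2$. Applying the lemma again, now with $H_1$ and $F'$, gives a clopen set $D$ with $1_D\preceq 1_{B_0}$ and $H_1D = X$. Finitely many $H_1$-translates of $D$ cover $X$, so there is $\delta>0$ with $\mu(D)\geq\delta$ for all $\mu\in M_1$.

	Apply Lemma~\ref{Lem:Fractional} to $A$ and $B_1$, obtaining $f_j$ and $g_j$ for $j<n$. Write $g_j = b_ja_j$ with $a_j\in G_1$ and $b_j\in G_2$, and fix $\eta>0$ with $2n\eta<\delta$. By the first item of Lemma~\ref{Lem:Abelian}, there are $u_j,w_j\in C(X,\N)$ with
	\begin{align*}
		\mu(f_j)&<\mu(u_j)\leq\mu(f_j)+\eta &&\text{for }\mu\in M_2,\\
		\mu(a_jf_j)+\eta&<\mu(w_j)\leq\mu(a_jf_j)+2\eta &&\text{for }\mu\in M_1.
	\end{align*}
	We now use the second item of that lemma three times.
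	\begin{itemize}
		\item
		For $\mu\in M_2$, we have $\mu(A)<\sum_j\mu(u_j)$. So $1_A\preceq\sum_j u_j$.
		\item
		For $\mu\in M_1\cap M_2$, we have $\mu(a_ju_j)\leq\mu(a_jf_j)+\eta<\mu(w_j)$, since $a_j$ preserves $M_2$. So $u_j\preceq a_ju_j\preceq w_j\preceq b_jw_j$.
		\item
		For $\mu\in M_1$, we have $\sum_j\mu(b_jw_j)\leq\sum_j\mu(g_jf_j)+2n\eta<\mu(B_1)+\mu(D)$, since each $b_j$ preserves $M_1$. So $\sum_j b_jw_j\preceq 1_{B_1}+1_D$.
	\end{itemize}
	Altogether, $1_A\preceq 1_{B_1}+1_D\preceq 1_{B_1}+1_{B_0} = 1_B$.
\end{proof}

\begin{rem}
	Freeness cannot be dropped from Theorem~\ref{IntroThm:Direct}, since $F_2\times F_2$ acts through its first factor on the subshift from Theorem~\ref{IntroThm:Subshift}. Our counterexamples all carry invariant measures, so they say nothing about amenable actions. Our methods also leave open whether comparison can fail for a free minimal flow of a one-ended group, such as a surface group.
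\end{rem}

\end{document}
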